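# Codimension-four bubbling in the Yang–Mills flow: rectifiability, the energy identity, and a counterexample to Waldron's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For sequences of Yang–Mills flows in dimension $n\ge5$ with locally bounded energy, we prove that the singular set is $(n-4)$-rectifiable and that its density is almost everywhere a finite sum of energies of Yang–Mills connections on $S^4$. No hypothesis on the dissipation is needed. We also construct a finite-energy flow on the unit ball of $\mathbb R^n$ that bubbles off an instanton along an entire $(n-4)$-plane in finite time. This disproves a conjecture of Waldron.

## 1. Introduction

Let $M$ be a Riemannian manifold without boundary, not necessarily complete, of dimension $n\ge5$. Put $m=n-4$ and fix a compact structure group. Let $A_i$ be smooth solutions of $\partial_tA=-D_A^*F_A$ on $M\times[0,\tau)$, $\tau<\infty$, with
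$$\sup_{i,t}\int_U|F_i(t)|^2<\infty\qquad\text{for all }U\Subset M.\tag{1}$$
As in [W1], let $\varphi_x$ be a cutoff equal to $1$ near $x$, let $\epsilon_0>0$ be the $\epsilon$-regularity constant, and set
$$\Phi_i(R,x,t)=\frac{R^{-m}}{(4\pi)^{n/2}}\int e^{-d(x,\cdot)^2/4R^2}\varphi_x^2|F_i(t)|^2,$$
$$\Sigma=\{x:\ \liminf_{R\to0}\liminf_{i\to\infty}\Phi_i(R,x,\tau-R^2)\ge\epsilon_0\}.$$

### Known results

**Theorem** (Waldron [W1, Theorem 1.1]). *The set $\Sigma$ is closed and has locally finite $\mathcal H^m$-measure. It is $m$-rectifiable provided that $|F_i(\tau_i)|^2dV$ converges for some $\tau_i\uparrow\tau$ and*
$$\lim_{\sigma\uparrow\tau}\liminf_{i\to\infty}\int_\sigma^\tau\!\!\int_U|D^*F_i|^2=0\qquad\text{for all }U\Subset M.\tag{2}$$

Under (2), at least one nontrivial bubble forms at almost every point of $\Sigma$ ([W1, Theorem 1.6]; see also Hong–Tian [HT] and Kelleher–Streets [KS]). Casey–Chan–Hong [CCH] recently gave another proof of rectifiability at infinite time. Zhai's preprint [Z] treats time slices of a single weak solution on $\mathbb R^n$, and [FWWZ] treats harmonic map flows.

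The *energy identity* says that bubbles account for all of the concentrated energy. For Yang–Mills connections it is due to Tian [T] and Rivière [R] under additional hypotheses, and to Naber–Valtorta [NV] in general. For the flow it is due to Hong–Schabrun [HS] in dimension four. I know of no previous proof for general flows in higher dimensions.

Waldron [W2, Theorem 1.1] proved that on any four-manifold, complete or not, a flow with finite energy and dissipation has no finite-time singularity. On this basis he made the following conjecture, with $M$ as above.

**Conjecture** [W1, Conjecture 1.8]. *If $A(t)$ is a smooth solution on $M\times[0,T)$ with $T<\infty$ and $\sup_t\int_M|F|^2<\infty$, then at time $T$ we have $\mathcal H^{n-4}(\Sigma)=0$, and the defect measure vanishes.*

### New results

By (4) below and Helly's theorem, after passing to a subsequence the limits
$$\mu_t=\lim_{i\to\infty}|F_i(t)|^2dV\quad(0\le t<\tau),\qquad \mu_*=\lim_{t\uparrow\tau}\mu_t$$
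exist. We call such a sequence *convergent*. A *bubble* is a non-flat Yang–Mills connection $B$ on $\mathbb R^4$ with $\mathcal E(B)=\int|F_B|^2<\infty$. Bubbles extend over $S^4$ [U], and their energies have a positive lower bound [BL].

**Theorem 1.** *Assume only (1).*

*(a) The set $\Sigma$ is $m$-rectifiable.*

*(b) If the sequence is convergent, then $\mu_*\llcorner\Sigma=\theta\,\mathcal H^m\llcorner\Sigma$. For $\mathcal H^m$-a.e. $x\in\Sigma$ there are bubbles $B_1,\dots,B_J$, $J\ge1$, with*
$$\theta(x)=16\pi^2\lim_{R\to0}\lim_{i\to\infty}\Phi_i(R,x,\tau-R^2)=\sum_{k=1}^J\mathcal E(B_k).$$
*Along a subsequence, the $B_k$ are blow-up limits of the restrictions of $A_i(t_i)$ to four-dimensional discs shrinking to $x$, where $t_i\to\tau$.*

*(c) If moreover $\tau_i\uparrow\tau$ and $|F_i(\tau_i)|^2dV\to\mu$, then $\mu\le\mu_*$. In particular the defect measure $\mu\llcorner\Sigma$ is always rectifiable. If (2) holds, then $\mu=\mu_*$.*

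Thus the energy identity holds for a single flow at a finite singular time. It also holds on a closed manifold along a subsequence of any $t_i\to\infty$. The finite-time statement is not vacuous:

**Theorem 2.** *For every $n\ge5$ there are $T<\infty$ and a smooth $SU(2)$ Yang–Mills flow on $B^n\times[0,T)$, where $B^n$ is the Euclidean unit ball, with the following properties. Put $V=B^n\cap(\mathbb R^{n-4}\times\{0\})$.*

1. $\sup_t\int_{B^n}|F|^2+\int_0^T\!\int_{B^n}|D^*F|^2<\infty$.
2. *At time $T$ we have $\Sigma=V$, and $F(t)\to0$ locally uniformly off $V$.*
3. *$|F(t)|^2dV\to\mathcal E_1\,\mathcal H^{n-4}\llcorner V$, where $\mathcal E_1$ is the energy of the charge-one instanton.*

So both assertions of the conjecture fail in every dimension $n\ge5$. The example lives on a ball, as the conjecture permits. It does not decide the question for closed or complete manifolds, but it shows that no local argument can prove the conjecture there.

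### Methods

Part (a) follows from Waldron's theorem by a time shift. The substance lies in (b) and in Theorem 2.

For (b) we slice as in Lin–Rivière [LR] and select bubbles in the manner of [DHR]. A Caccioppoli inequality weighted by the regularity scale shows that a typical slice is almost Yang–Mills. A Weitzenböck formula in an adapted conformal metric then removes all necks at once.

In Theorem 2, the scale and framing of a slowly varying instanton form a quaternion $\phi(y,t)$, which solves the heat equation to leading order. A complex translate of the heat kernel can be nowhere zero for $t<0$ and yet tend to zero on an interval as $t\uparrow0$; compare [RW]. We perturb this to an exact solution. The gluing draws on Brendle's elliptic construction [Br] and on the inner–outer method of [DPW, DPPW].

## 2. Rectifiability and tangent flows

We use the following standard facts; see [W1, §2] and [W2, §2]. They hold uniformly for smoothly convergent metrics. For a test function $\varphi$,
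$$\Big|\frac d{dt}\int\varphi|F|^2+2\int\varphi|D^*F|^2\Big|\le C\int|\nabla\varphi||F||D^*F|.\tag{3}$$
Together with (1), this gives
$$-3\int\varphi^2|D^*F|^2-C_\varphi\le\frac d{dt}\int\varphi^2|F|^2\le-\int\varphi^2|D^*F|^2+C_\varphi.\tag{4}$$
The stress-energy tensor $S_{jk}=\langle\iota_jF,\iota_kF\rangle-\frac12g_{jk}|F|^2$ satisfies
$$|\operatorname{div}S|\le C|F||D^*F|.\tag{5}$$
Hamilton's monotonicity formula [W1, Theorem 2.1] says that for small $R_2\le R_1$,
$$\Phi_i(R_2,x,t)\le e^{C(R_1-R_2)}\Phi_i(R_1,x,t-R_1^2+R_2^2)+C(R_1^2-R_2^2).\tag{6}$$
Hence, locally uniformly in $x$ and for $t\ge\tau/2$,
$$\int_{B_R(x)}|F_i(t)|^2\le CR^m.\tag{7}$$
This bound is preserved by rescaling.

We use $\epsilon$-regularity [W1, Lemma 2.2] in the following form. If (7) holds and $F_i\to0$ in $L^2_{loc}$ on an open subset of space-time, then $F_i\to0$ locally uniformly there. Also, a curvature bound gives interior bounds on all covariant derivatives of the curvature, and hence smooth subconvergence modulo gauge [U].

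Throughout, $\beta:\mathbb R\to[0,1]$ is smooth, equals $1$ on $[-1,1]$, and has support in $(-2,2)$.

**Proof of Theorem 1(a).** Passing to a subsequence only enlarges $\Sigma$. Let $U_k\Subset M$ exhaust $M$, and put $d_{i,k}(t)=\int_0^t\int_{U_k}|D^*F_i|^2$. These functions are nondecreasing, and by (4) they are bounded uniformly in $i$. So we may assume $d_{i,k}\to d_k$ pointwise on $[0,\tau)$.

Choose $\delta_i\downarrow0$ so slowly that $d_{i,k}(\tau-\delta_i)\to d_k(\tau-)$ for every $k$. Put $\tilde A_i(t)=A_i(t-\delta_i)$ on $[\tau/2,\tau)$. For $\sigma'<\sigma<\tau$,
$$\limsup_i\int_\sigma^\tau\!\!\int_{U_k}|D^*\tilde F_i|^2\le d_k(\tau-)-d_k(\sigma').$$
So every subsequence of $\tilde A_i$ satisfies (2). By Waldron's theorem, some subsequence has a rectifiable singular set $\tilde\Sigma$. (The choice of $\varphi_x$ does not affect the singular set.)

Fix a small $R$ and let $R_i^2=R^2+\delta_i$. By (6) and (1),
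$$\Phi_i(R,x,\tau-R^2)\le\Phi_i(R_i,x,\tau-R_i^2)+o(1)=\tilde\Phi_i(R,x,\tau-R^2)+o(1).$$
Hence $\Sigma\subset\tilde\Sigma$. ∎

**Proof of Theorem 1(c).** Integrate (4) from $\sigma$ to $\tau_i$. Let $i\to\infty$ and then $\sigma\uparrow\tau$. The right inequality gives $\mu\le\mu_*$. Under (2), the left one gives $\mu\ge\mu_*$. ∎

**Reduction of Theorem 1(b).** By (7), $\mu_*\llcorner\Sigma=\theta\mathcal H^m\llcorner\Sigma$ with $\theta$ locally bounded. By (a) and the standard density theorems, at almost every $x\in\Sigma$ the $m$-dimensional blow-ups of $\mu_*$ converge to $\theta(x)\mathcal H^m\llcorner T_x\Sigma$.

We may assume $|D^*F_i|^2dV\,dt\to\omega$ on $M\times(0,\tau)$, with $\omega(U\times(0,\tau))<\infty$ for open $U\Subset M$. By Vitali's lemma, the set of $x\in U$ with
$$\limsup_{R\to0}R^{-m}\omega\big(B_R(x)\times(\tau-R^2,\tau)\big)>\varepsilon$$
has $\mathcal H^m$-measure at most $C\varepsilon^{-1}\omega(U\times(\sigma,\tau))$ for every $\sigma<\tau$. So this $\limsup$ vanishes almost everywhere.

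Fix $x\in\Sigma$ with both properties. By (3), (7) and Cauchy–Schwarz, for each $t<0$ the blow-up of $\mu_{\tau+R^2t}$ at scale $R$ also converges to $\theta(x)\mathcal H^m\llcorner T_x\Sigma$. Since (7) controls the Gaussian tails,
$$\lim_{R\to0}\lim_i\Phi_i(R,x,\tau-R^2)=\theta(x)/16\pi^2.$$
In particular $\theta(x)>0$. A diagonal sequence of rescalings about $(x,\tau)$ now satisfies the hypotheses of the following proposition, which therefore proves (b).

## 3. The energy identity

Write $x=(y,z)\in\mathbb R^m\times\mathbb R^4$.

**Proposition 3.** *Let $A_i$ be flows on an exhaustion of $\mathbb R^n\times(-\infty,0)$, for metrics converging locally smoothly to the Euclidean one, and assume (7). Suppose that $D^*F_i\to0$ in $L^2_{loc}$, and that $|F_i(t)|^2dV\to\theta\mathcal H^m\llcorner\{z=0\}$ for all $t<0$, where $\theta>0$. Then $\theta$ is a finite sum of energies of bubbles, obtained by blowing up slices $A_i(t_i)|_{\{y_i\}\times B_1^4}$.*

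We pass to subsequences freely and often omit the index $i$. Put $w=(\iota_{\partial/\partial y^\alpha}F)_{\alpha=1}^m$. By $\epsilon$-regularity, $F\to0$ locally uniformly on $\{z\ne0\}$.

**Step 1: $w\to0$ in $L^2_{loc}$.** In coordinates, (5) gives
$$\sum_j\partial_jT_{jk}\to0\ \text{ in }L^1_{loc},\qquad T_{jk}=\langle\iota_jF,\iota_kF\rangle-\tfrac12\delta_{jk}|F|^2+o(1)|F|^2.\tag{8}$$
The trace of $T$ over the four $z$-directions is $-|w|^2+o(1)|F|^2$. Testing (8) with the vector field $\varphi\,z\cdot\partial_z$ yields
$$\iint\varphi|w|^2\le C\iint|z||\nabla\varphi||F|^2+o(1)\to0.$$
Returning to (8), we obtain
$$\partial_{y^\alpha}|F|^2=\operatorname{div}q_\alpha+p_\alpha,\qquad q_\alpha,p_\alpha\to0\ \text{ in }L^1_{loc}.\tag{9}$$
This last deduction uses only that $F$ is bounded, and that $w,D^*F\to0$, in $L^2_{loc}$.

**Step 2: most slices have energy close to $\theta$.** This is Allard's constancy argument [A]. Put $E(y,t)=\int\beta(|z|)|F|^2dz$. By (9), for almost every $t$ we have $\nabla_yE=\operatorname{div}_yq+p$ with $q,p\to0$ in $L^1_{loc}(\mathbb R^m)$. With $\zeta=\beta(|y|)$,
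$$\nabla\big(\zeta(E-\theta)\big)=\operatorname{div}(\zeta q)+(\zeta p-q\nabla\zeta)+(E-\theta)\nabla\zeta.$$
Convolve with the gradient of the Newtonian kernel to recover $\zeta(E-\theta)$. The first term tends to zero in measure, by the weak $(1,1)$ Calderón–Zygmund estimate. The second tends to zero in $L^1_{loc}$. The third tends to zero uniformly on $B_{1/2}$, because $E-\theta\rightharpoonup0$ as measures. Thus $E\to\theta$ in measure on $B_{1/2}^m\times[-4,-3]$.

**Step 3: a weighted Caccioppoli inequality.** On $Q=\{|y|\le3,\ |z|\le3,\ -6\le t\le-1\}$ define the regularity scale $r>0$ by
$$r(x,t)^2=\min_{(x',t')\in Q}\Big\{|x-x'|^2+|t-t'|+\frac1{1+|F|(x',t')}\Big\}.$$
Then $r^2(1+|F|)\le1$, $|\nabla r|\le1$ and $|\partial_tr^2|\le1$. On the parabolic ball of radius $r(x,t)/2$ about $(x,t)$ we have $|F|\le2r(x,t)^{-2}$. At some point within parabolic distance $r(x,t)$ we have $1+|F|\ge r(x,t)^{-2}$.

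The curvature satisfies $(\partial_t+\nabla^*\nabla)F_{jk}=\pm2g^{ab}[F_{ja},F_{kb}]+Rm\,\#\,F$. When $j$ is a $y$-index, the bracket contains a factor $w$. Hence
$$|(\partial_t+\nabla^*\nabla)F|\le Cr^{-2}|F|,\qquad |(\partial_t+\nabla^*\nabla)w|\le Cr^{-2}|w|+o(1)(|F|+|\nabla F|).$$
Let $\varphi$ be a cutoff supported inside $Q$. Testing the first equation with $\varphi^2r^2F$ gives $\iint\varphi^2r^2|\nabla F|^2\le C$. Testing the second with $\varphi^2r^2w$ then gives
$$\iint\varphi^2r^2|\nabla w|^2\le C\iint_Q|w|^2+o(1)\to0.$$
Let $a$ denote the restriction of $A(t)$ to $\{y\}\times B^4_2$, with the Euclidean metric. Since
$$|D_a^*F_a|\le C(|D^*F|+|\nabla w|)+o(1)(|F|+|\nabla F|),$$
we conclude that
$$\iint\varphi^2r^2|D_a^*F_a|^2\to0.\tag{10}$$

**Step 4: choice of a slice.** The continuous functions
$$G(y,t)=\int_{B_2^4}\big(|w|^2+|D^*F|^2+r^2|D_a^*F_a|^2\big)dz$$
tend to zero in $L^1(B_2^m\times[-5,-2])$. By Step 2 and the weak maximal inequality, we can choose $(y_i,t_i)\in B^m_{1/2}\times[-4,-3]$ at which $E\to\theta$ and the parabolic maximal function of $G$ tends to zero. From now on, $a$ and $r(z)$ refer to this slice. Then
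$$\int_{B_1}|F_a|^2\to\theta,\qquad\int_{B_1}r^2|D_a^*F_a|^2\to0.\tag{11}$$

A *scale* is a sequence $(z_i,\lambda_i)\to(0,0)$ with $\lambda_i>0$. Rescale parabolically by $\lambda_i$ about $(y_i,z_i,t_i)$. The rescalings have two properties.

* **(P1)** By the maximal function bound, the rescaled $w$ and $D^*F$ tend to zero in $L^2_{loc}$. By (3) and (9), every limit of the rescaled measures $|F|^2dV\,dt$ is invariant under translations in $y$ and $t$.
* **(P2)** Suppose $r(z_i+\lambda_i\,\cdot)/\lambda_i$ is locally bounded below outside a finite set. Then the rescaled slices subconverge there smoothly modulo gauge. By (11) and removal of singularities [U], the limit is flat or a bubble. In the second case we call the scale *bubbling*.

**Step 5: extracting all bubbles.** Call two scales *distinct* if $\lambda/\lambda'+\lambda'/\lambda+|z-z'|/\lambda\to\infty$. Let $(z^k,\lambda^k)$, $1\le k\le J$, be pairwise distinct bubbling scales, with bubbles $B_k$.

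After passing to a subsequence, let $P_k\subset\mathbb R^4$ be the set of finite limits of $(z^l-z^k)/\lambda^k$, over those $l$ with $\lambda^l/\lambda^k\to0$. For compact sets $K_k\subset\mathbb R^4\setminus P_k$, the sets $z^k+\lambda^kK_k$ are eventually disjoint. Therefore
$$\sum_k\mathcal E(B_k)\le\theta.\tag{12}$$
By the energy gap, we can choose a subsequence and such a family with $J\ge0$ as large as possible. Set
$$\rho_0=(1+|z|^2)^{1/2},\qquad\rho_k=\big(|z-z^k|^2+(\lambda^k)^2\big)^{1/2},\qquad u=\sum_{k=0}^J\rho_k^{-1}.$$
Since $|\nabla u|\le u^2$, the function $1/u$ is $1$-Lipschitz.

*Claim 1. There is $c>0$ with $ru\ge c$ on $\bar B_1$ for all large $i$.*

Suppose not. Let $z_i$ minimize $ru$, with minimum tending to zero, and put $\lambda_i=r(z_i)$. Then $\lambda_i\to0$, which forces $z_i\to0$. By minimality and the Lipschitz bound, $r\ge\lambda_i/2$ on $B_{L\lambda_i}(z_i)$ for each fixed $L$ and large $i$. So the rescaled flows have bounded curvature near the whole slice, and (P2) gives a limit on $\mathbb R^4$.

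Suppose this limit is flat. Near the slice, the rescaled $|F|^2$ converges locally uniformly to a function independent of $(y,t)$, and $w\to0$. This function therefore vanishes. By (P1), the limit measure vanishes everywhere, so the rescaled curvatures tend to zero locally uniformly. This contradicts $r(z_i)=\lambda_i$.

Hence $(z_i,\lambda_i)$ is bubbling. It is distinct from the other scales because $\lambda_i/\rho_k(z_i)\to0$. This contradicts maximality and proves the claim.

Claim 1 and $\theta>0$ imply $J\ge1$. Claim 1 also shows that the convergence to $B_k$ is smooth off $P_k$. Define
$$H_k=\rho_k/\lambda^k+\lambda^ku,\qquad H=\min_{1\le k\le J}H_k.$$
Then $|\nabla H|\le uH$. In the $k$-th rescaled coordinates, $\{H_k\le L\}$ eventually lies in a fixed compact subset of $\mathbb R^4\setminus P_k$. It contains any given compact subset once $L$ and $i$ are large. Hence
$$\limsup_i\int_{\{H\le2L\}}|F_a|^2\le\sum_k\mathcal E(B_k),\qquad\lim_{L\to\infty}\limsup_i\int_{\{L\le H\le2L\}}|F_a|^2=0.\tag{13}$$

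*Claim 2. Given $\varepsilon>0$, we have $|F_a|\le\varepsilon u^2$ on $B_1\cap\{H\ge L\}$ for all large $L$ and $i$.*

Otherwise there are $z_i$ with $H(z_i)\to\infty$ and $|F_a|(z_i)>\varepsilon u(z_i)^2$. Then $z_i\to0$ and $\lambda_i:=1/u(z_i)\le\rho_1(z_i)\to0$. The function $\lambda_iu(z_i+\lambda_i\,\cdot)$ is at most $2$ on $B_{1/2}$ and is locally bounded off a finite set. By Claim 1 and (P2), the scale $(z_i,\lambda_i)$ is bubbling. It is distinct from the $k$-th scale, since otherwise $H_k(z_i)$ would be bounded along a subsequence. This again contradicts maximality.

**Step 6: the necks carry no energy.** In $\mathbb R^4$ we have $-\Delta\rho_k^{-1}\ge\rho_k^{-3}$. So the conformally flat metric $u^2|dz|^2$ has scalar curvature
$$-6u^{-3}\Delta u\ge6(J+1)^{-2}.$$
On a conformally flat four-manifold, the Weitzenböck formula for compactly supported bundle-valued $2$-forms [FU] gives
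$$\int|D_a\xi|^2+|D_a^*\xi|^2\ge\int\big(\tfrac13\mathrm{scal}-C|F_a|\big)|\xi|^2.$$
Apply this in the metric $u^2|dz|^2$ to $\xi=\zeta F_a$, where $\zeta=\beta(2|z|)(1-\beta(H/L))$. Use the Bianchi identity and Claim 2 with $\varepsilon$ small. In Euclidean terms we get
$$\int\zeta^2|F_a|^2\le C_J\int u^{-2}|\nabla\zeta|^2|F_a|^2+C_J\int_{B_1}u^{-2}|D_a^*F_a|^2.$$
The last integral tends to zero by Claim 1 and (11). Also $|\nabla\zeta|\le Cu$, and $\nabla\zeta$ is supported in $\{L\le H\le2L\}\cup\{\frac12\le|z|\le1\}$.

Let $i\to\infty$ and then $L\to\infty$. By (11) and (13), $\theta\le\sum_k\mathcal E(B_k)$. Together with (12), this proves Proposition 3 and Theorem 1. ∎

## 4. The ansatz and two linear estimates

It suffices to prove Theorem 2 for $n=5$, since we can pull back by a projection $\mathbb R^n\to\mathbb R^5$. Write $x=(y,z)\in\mathbb R\times\mathbb H$ and $\mathfrak{su}(2)=\operatorname{Im}\mathbb H$. The singular time will be $t=0$.

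A *form* is a time-dependent $\operatorname{Im}\mathbb H$-valued $1$-form in $x$. It is *even* if it is invariant under pullback by $z\mapsto-z$. We write $\partial$ for ordinary spatial derivatives.

For a connection $\mathbb A$ on space-time put
$$Y(\mathbb A)_l=F_{tl}-\sum_k\nabla_kF_{kl},$$
with $k,l$ spatial indices. If $\mathbb A$ is smooth and $Y(\mathbb A)=0$, then gauging away its $dt$-component by an ODE gives a smooth Yang–Mills flow. For a form $a$, direct expansion gives
$$Y\Big(\mathbb A+a+\sum_k\nabla_ka_k\,dt\Big)=Y(\mathbb A)+P_{\mathbb A}a+N(a),\tag{14}$$
where
$$(P_{\mathbb A}a)_l=\nabla_ta_l-\sum_k\nabla_k\nabla_ka_l+2\sum_k[F_{kl},a_k],\qquad N(a)=a\,\#\,\nabla a+a\,\#\,a\,\#\,a.$$

### 4.1. Framed instantons

Pull back the standard instanton $\operatorname{Im}(\bar X\,dX)/(1+|X|^2)$ by $X=q^{-1}z$, where $(z,q)\in\mathbb H\times(\mathbb H\setminus0)$. With $\rho_q^2=|z|^2+|q|^2$ and $\vartheta=dz-dq\,q^{-1}z$, the resulting connection and its curvature are
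$$\mathcal A=\rho_q^{-2}\operatorname{Im}(\bar z\vartheta),\qquad\mathcal F=|q|^2\rho_q^{-4}\,\bar\vartheta\wedge\vartheta.$$
For fixed $q$, this restricts to the instanton $A_q=\rho_q^{-2}\operatorname{Im}(\bar z\,dz)$ of scale $|q|$. Orient $\mathbb H$ so that $A_q$ is anti-self-dual, and put $\mathcal D=(D_{A_q}^*,\sqrt2D_{A_q}^+)$.

For $v\in\mathbb H$, regarded as a constant vector in the $q$-direction, define $1$-forms in $z$ by
$$Z_qv=\mathcal F(v,\cdot)=-2\rho_q^{-4}\operatorname{Im}(\bar zq\bar v\,dz),\qquad W_q(v)=\nabla^{\mathcal A}_v(Z_qv).$$
These formulas give
$$|Z_qv|\le C|q||v|\rho_q^{-3},\qquad|W_q(v)|\le C|v|^2\rho_q^{-3},\qquad|\mathcal F(v,v')|\le C|v||v'|\rho_q^{-2}.\tag{15}$$
A derivative in $q$ costs at most a factor $C/|q|$ in these bounds.

In the quaternionic norm, $|Z_qv|^2=12|q|^2|z|^2\rho_q^{-8}|v|^2$. By scaling,
$$\int\langle Z_qv,Z_qv'\rangle dz=C_0\langle v,v'\rangle,$$
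with $C_0$ independent of $q$. For a form $f$, define the $\mathbb H$-valued function $\Pi_qf$ of $(y,t)$ by
$$\langle\Pi_qf,v\rangle=C_0^{-1}\int\langle f,Z_qv\rangle dz.$$

**Lemma 4.** *(i) $\mathcal DZ_qv=0$.*

*(ii) $\Pi_qW_q(v)=0$.*

*(iii) If $b$ is an even $1$-form on $\mathbb H$ with $\mathcal Db=0$ and $b=O(|z|^{-1-\gamma})$ for some $\gamma>0$, then $b=Z_qv$ for some $v$.*

*Proof.* (i) The form $Z_qv=\partial_vA_q-D_{A_q}(\mathcal A(v))$ is an infinitesimal deformation of instantons, so $D^+Z_qv=0$. Also $Z_qv=-\iota_{pz}F_{A_q}$ with $p=vq^{-1}$. Since $A_q$ is Yang–Mills, $D^*Z_qv$ is a multiple of $\operatorname{Im}\sum_e\bar e\bar pe$, summed over $e=1,i,j,k$. This sum equals $4\operatorname{Re}p$, which is real.

(ii) Let $\Gamma(v_1,v_2,v_3)=\int\langle\nabla_{v_1}Z_qv_2,Z_qv_3\rangle dz$. It is antisymmetric in the last two arguments, because $C_0$ is constant. By the Bianchi identity,
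$$\nabla_{v_1}Z_qv_2-\nabla_{v_2}Z_qv_1=-D_{A_q}\mathcal F(v_1,v_2).$$
This is $L^2$-orthogonal to $Z_qv_3$ by (i) and (15). So $\Gamma$ is symmetric in the first two arguments. The two symmetries force $\Gamma=0$.

(iii) First drop the evenness assumption. On $S^4$, the form $b$ lies in $L^p$ for some $p>4$, and $D^+b=0$ holds weakly across $\infty$. By Hodge theory, $b=b_0+D\xi$ uniquely, where $\xi\in W^{1,p}\subset C^0$ and $b_0$ lies in the five-dimensional deformation space [AHS].

If $b_0=0$ and $\xi(\infty)=0$, then $|\xi|$ is subharmonic on $\mathbb R^4$ and tends to zero, so $b=0$. The solution space therefore has dimension at most $5+3$. It is spanned by the four even forms $Z_qv$ and the four odd forms $\iota_eF_{A_q}$. ∎

For a nowhere zero function $\phi(y,t)\in\mathbb H$, let $\mathbb A_\phi$ be the pullback of $\mathcal A$ by $q=\phi(y,t)$, and put $P_\phi=P_{\mathbb A_\phi}$. The mixed curvature components are $Z_\phi\phi_t$ and $Z_\phi\phi_y$. Since each slice is Yang–Mills, Lemma 4(i) gives
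$$Y(\mathbb A_\phi)=Z_\phi(\phi_t-\phi_{yy})-W_\phi(\phi_y)+\mathcal F(\phi_t,\phi_y)\,dy.\tag{16}$$

### 4.2. The inner estimate

For constant $q$ we have $P_q=\partial_t-\partial_y^2+L$. Here $L=\nabla_z^*\nabla_z$ on the $dy$-component and $L=\mathcal D^*\mathcal D$ on the $dz$-components. Anti-self-duality also gives $\mathcal D\mathcal D^*=\nabla_z^*\nabla_z$ [FU].

The *forward solution* of $P_qb=f$ is the unique solution that vanishes for $t\ll0$ and is bounded on each half-space $\{t\le T\}$.

**Lemma 5.** *Let $0<\gamma<1$. Let $f$ be an even, continuous, compactly supported form on $\mathbb R^5\times\mathbb R$, and let $b$ be the forward solution of $P_qb=f$. Then $b$ is even, $(\partial_t-\partial_y^2)\Pi_qb=\Pi_qf$, and*
$$\sup\rho_q^{1+\gamma}\big(|b|+\rho_q|\partial b|\big)\le C_\gamma\Big(\sup\rho_q^{3+\gamma}|f|+|q|^{\gamma-1}\sup|\Pi_qb|\Big).$$

*Proof.* Evenness follows from uniqueness. Since $P_q$ and $|\Pi_qb|$ depend only on $|q|$, by scaling we may take $q=1$. Write $\rho=\rho_1$. Kato's inequality and a direct computation give
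$$(\partial_t-\Delta)|b|\le C\rho^{-4}|b|+|f|,\qquad-\Delta\rho^{-1-\gamma}\ge(1-\gamma^2)\rho^{-3-\gamma}.$$
Comparison with a multiple of $e^{Ct}\rho^{-1-\gamma}$ shows that $N_T=\sup_{t\le T}\rho^{1+\gamma}|b|$ is finite. Interior estimates on cylinders of radius $\rho/2$ bound $\rho^{2+\gamma}|\partial b|$ by $C(N_T+\sup\rho^{3+\gamma}|f|)$. This decay justifies integrating against $Z_1v$, which gives the equation for $\Pi_1b$.

It remains to bound $N_T$ independently of $T$. Comparison with multiples of $\rho^{-1-\gamma}$ gives
$$N_T\le C\sup_{t\le T}\big(\rho^{\gamma-1}|b|+\rho^{3+\gamma}|f|\big).$$
Since $\rho^{\gamma-1}|b|\le\rho^{-2}N_T$, there is $R_0=R_0(\gamma)$ with
$$N_T\le C\sup_{|z|\le R_0,\ t\le T}|b|+C\sup\rho^{3+\gamma}|f|.$$

Suppose the estimate fails. Take a sequence with $N_T=1$ and right-hand side tending to zero. Translate in $(y,t)$ so that $|b|\ge c>0$ at a point $(0,z,0)$ with $|z|\le R_0$. In the limit we obtain a nonzero even solution of $P_1b=0$ on $\{t\le0\}$ with
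$$|b|+\rho|\partial b|\le C\rho^{-1-\gamma},\qquad\Pi_1b=0.$$
The last identity holds by dominated convergence, since $\rho^{-4-\gamma}$ is integrable on $\mathbb R^4$.

Write $b=b'dy+b''$. Both $|b'|$ and $|\mathcal Db''|$ are ancient subsolutions of the scalar heat equation, bounded by $C/\rho$. Since $e^{h\Delta}\rho^{-1}\to0$ as $h\to\infty$, both vanish. Lemma 4(iii) and $\Pi_1b=0$ now give $b=0$, a contradiction. ∎

### 4.3. Solving the heat equation with decay at $t=0$

From now on $s=-1/t$.

**Lemma 6.** *For $d\ge1$ and $\kappa\ge10$ there is a linear operator $\mathcal G_\kappa$ with the following property. If $f$ is continuous on $\mathbb R^d\times[-1,0)$ and $|f|\le e^{-\kappa s}$, then $(\partial_t-\Delta)\mathcal G_\kappa f=f$ and*
$$|\mathcal G_\kappa f|+|\partial\mathcal G_\kappa f|\le C_\kappa e^{-(\kappa-8)s}\qquad(|x|\le4).$$
*The operator commutes with $O(d)$. On such $f$ it is continuous for locally uniform convergence.*

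*Proof.* We use the Appell transform. Let $\Psi=s^{d/2}e^{s|x|^2/4}$ and $u(x,t)=\Psi\,v(sx,s)$. Then
$$(\partial_t-\Delta)u=s^2\Psi\,(v_s-\Delta v)(sx,s).$$
So we must solve $v_s-\Delta v=G$ on $\mathbb R^d\times[1,\infty)$, where $|G|\le e^{-\kappa s}$.

Let $\Lambda$ be the Fourier multiplier with a smooth radial symbol equal to $1$ for $|\xi|^2\le\kappa-2$ and to $0$ for $|\xi|^2\ge\kappa-1$. Solve the high frequencies forward and the low frequencies backward:
$$v(s)=\int_1^se^{(s-\sigma)\Delta}(1-\Lambda)G(\sigma)\,d\sigma-\int_s^\infty e^{(s-\sigma)\Delta}\Lambda G(\sigma)\,d\sigma.$$
For $h>0$, the kernels of $e^{h\Delta}(1-\Lambda)$ and $e^{-h\Delta}\Lambda$ have $W^{1,1}$-norms at most
$$C(1+h^{-1/2})(1+h)^Ne^{-(\kappa-2)h}\qquad\text{and}\qquad C(1+h)^Ne^{(\kappa-1)h},$$
with $N=N(d)$. For $h\le1$ the first kernel is the heat kernel minus a Schwartz function. The remaining bounds follow by differentiating the symbols.

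Hence $|v|+|\nabla v|\le Ce^{-(\kappa-3)s}$, which gives the estimate. Continuity follows from dominated convergence and interior estimates. ∎

## 5. Proof of Theorem 2

### 5.1. Set-up

Let $K$ be large and $t_0>0$ small. Put
$$\ell=e^{-Ks},\qquad\delta=\ell^{0.1},\qquad\rho=(|z|^2+\ell^2)^{1/2},\qquad\phi_0=s^{1/2}\exp\Big(\frac s4\big(y+2i\sqrt K\big)^2\Big).$$
Then $\phi_0$ solves the heat equation, and $|\phi_0|=s^{1/2}e^{sy^2/4}\ell$.

We write $X\lesssim X'$ if $X\le C(K)e^{Cs}X'$, where $C$ is an absolute constant and $C(K)$ depends only on $K$. Note that $e^{Cs}=\ell^{-C/K}$, and that only finitely many such estimates occur. So we may fix $K$ large, and then $t_0$ small, so that each of them implies $X\le\ell^{-0.01}X'$ for $-3t_0\le t<0$.

Define
$$\Omega_k=[-k,k]\times[-kt_0,0),\qquad\beta_R=\beta(|z|/R),\qquad\chi_0=\beta(y)\beta(t/t_0),\qquad\chi=\chi_0\beta_1.$$
Note that $|\partial_t\chi_0|\le Cs$.

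Both $\delta'$ and $\delta\,\ell'/\ell$ are small. So we can cover $\Omega_2$ by a locally finite family of squares $Q_j\subset\Omega_3$ of bounded overlap, with centres $(y_j,t_j)$ and sides $\delta(t_j)$. On $Q_j$, the function $\ell$ is within a factor $2$ of $\ell_j=\ell(t_j)$. We choose the squares together with functions $\zeta_j,\tilde\zeta_j\in C_c^\infty(Q_j;[0,1])$ such that:

* $\sum_j\zeta_j=1$ near $\Omega_2$;
* $\tilde\zeta_j=1$ on $\operatorname{supp}\zeta_j$;
* the $k$-th derivatives of $\zeta_j$ are $O(\delta^{-k})$.

Let $\alpha=0.01$. Let $\mathcal C$ be the set of pairs $(\psi,f)$ such that:

* $\psi:\Omega_3\to\mathbb H$ has parabolic $C^{2+\alpha}$-norm at most $1$, and $|\psi|,|\psi_y|,|\psi_{yy}|,|\psi_t|\le\ell^{1.02}$;
* $f$ is an even continuous form on $\{t<0\}$, supported in $\operatorname{supp}\chi$, with $|f|\le\ell^{2.05}\rho^{-3}$.

With locally uniform convergence of $\psi,\psi_y,\psi_{yy},\psi_t$ and $f$, this is a nonempty closed convex subset of a Fréchet space. We shall define a map $\mathcal C\to\mathcal C$ whose fixed points give solutions.

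Given $(\psi,f)\in\mathcal C$, put $\phi=\phi_0+\psi$ and $q_j=\phi(y_j,t_j)$. Then
$$|\phi|\ge\ell/2,\qquad|\phi|+|\phi_y|+|\phi_{yy}|+|\phi_t|\lesssim\ell,\qquad|\phi-q_j|\lesssim\delta\ell\ \text{ on }Q_j.\tag{17}$$
In particular $\rho/2\le\rho_\phi\lesssim\rho$.

### 5.2. The inner correction

Put
$$f_j=\tilde\zeta_j\big(f+\beta_2W_{q_j}(\phi_y)\big).$$
By (15), the contribution of $f$ to $\Pi_{q_j}f_j$ is $\lesssim\ell^{3.05}\int\rho^{-6}dz\lesssim\ell^{1.05}$. By Lemma 4(ii), the contribution of $\beta_2W$ equals that of $(\beta_2-1)W$, which is $\lesssim\ell^3$. Thus
$$|\Pi_{q_j}f_j|\lesssim\ell_j^{1.05}.$$

Let $\Gamma_j$ be the heat kernel in $(y,t)$ multiplied by $\beta(y/\ell_j)\beta(t/\ell_j^2)$. Then $\|\Gamma_j\|_{L^1}\le2\ell_j^2$. Moreover, $(\partial_t-\partial_y^2)\Gamma_j$ is the Dirac mass minus a function $J_j$, which is a fixed $C_c^\infty$ kernel rescaled parabolically to scale $\ell_j$.

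Let $\sigma_j=1+O(|q_j|^2)$ be the number for which $\Pi_{q_j}(\sigma_j\beta_2Z_{q_j}v)=v$ for all $v$. Put $\eta_j=J_j*\Pi_{q_j}f_j$, and let $b_j$ be the forward solution of
$$P_{q_j}b_j=f_j-\sigma_j\beta_2Z_{q_j}\eta_j.$$
The right side is supported in $\{|z|\le4\}$ and is $\lesssim\ell_j^2\rho_{q_j}^{-3}$. By Lemma 5 and uniqueness, $\Pi_{q_j}b_j=\Gamma_j*\Pi_{q_j}f_j$, which is $\lesssim\ell_j^{3.05}$.

Apply the estimate of Lemma 5 with $\gamma=1/K$, noting that $\rho^{-\gamma}\le e^s$. With $b=\sum\zeta_jb_j$ and $h=\sum\zeta_j\eta_j$, we obtain
$$|b_j|+\rho|\partial b_j|\lesssim\ell^2\rho^{-1}\ \text{ over }Q_j,\qquad|h|+\ell|h_y|+\ell^2|h_t|\lesssim\ell^{1.05}.\tag{18}$$
The function $h$ is smooth.

From now on we work on $\Omega_2\times\{|z|\le2\}$. There (16) gives
$$Y(\mathbb A_\phi)+P_\phi b=Z_\phi(\psi_t-\psi_{yy}-h)+f+\mathcal R,\tag{19}$$
where
$$\begin{aligned}\mathcal R={}&\mathcal F(\phi_t,\phi_y)\,dy+\sum_j\zeta_j\big[(W_{q_j}-W_\phi)(\phi_y)+(Z_\phi-\sigma_jZ_{q_j})\eta_j\big]\\&+\sum_j\zeta_j(P_\phi-P_{q_j})b_j+\sum_j[P_\phi,\zeta_j]b_j.\end{aligned}$$
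We estimate the four terms using (15), (17) and (18).

* The first is $\lesssim\ell^2\rho^{-2}$.
* The second is $\lesssim\delta\ell^2\rho^{-3}$.
* For the third, note that the $dt$-component of $\mathbb A_\phi-A_{q_j}$ is $\lesssim1$, and that its spatial part $B$ satisfies $\rho|B|+\rho^2|\partial B|\lesssim\delta+\rho$. So the third term is $\lesssim(\delta+\rho)\ell^2\rho^{-3}$.
* The fourth is $\lesssim\delta^{-1}\ell^2\rho^{-2}+\delta^{-2}\ell^2\rho^{-1}$.

Altogether, $|\mathcal R|\lesssim(\delta+\rho/\delta+\rho^2/\delta^2)\ell^2\rho^{-3}$. Splitting at $|z|=\delta^2$ gives
$$|\beta_{\delta^2}\mathcal R|\lesssim\ell^{2.1}\rho^{-3},\qquad|(1-\beta_{\delta^2})\mathcal R|\lesssim\ell^{1.5}.\tag{20}$$

### 5.3. The outer correction

On $\{z\ne0\}$ let $g=\phi^{-1}z/|\phi^{-1}z|$, and let $\mathbb A^\flat=g^{-1}dg$ be the associated flat space-time connection. Then
$$\mathbb A_\phi-\mathbb A^\flat=-|\phi|^2\rho_\phi^{-2}\,\mathbb A^\flat.\tag{21}$$
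The operator $P^\flat=P_{\mathbb A^\flat}$ is the componentwise heat operator conjugated by $g$. Using (20) and Lemma 6, define the even form
$$c=-g^{-1}\,\mathcal G_{1.4K}\big(g\,\chi(1-\beta_{\delta^2})\mathcal R\,g^{-1}\big)\,g.$$
It satisfies
$$P^\flat c=-\chi(1-\beta_{\delta^2})\mathcal R,\qquad|c|+|\nabla^\flat c|\lesssim\ell^{1.4}.$$

Put
$$a=b+(1-\beta_\ell)c,\qquad\mathcal R'=P_\phi\big((1-\beta_\ell)c\big)-(1-\beta_\ell)P^\flat c.$$
The expression $\mathcal R'$ involves only $c$ and its first spatial derivatives.

On $\{|z|\ge\ell\}$, the difference (21) is $\lesssim\ell^2\rho^{-3}$. The spatial derivatives of its spatial part are $\lesssim\ell^2\rho^{-4}$, and so is the spatial curvature of $\mathbb A_\phi$. The terms containing derivatives of $\beta_\ell$ are $\lesssim\ell^{-2}\ell^{1.4}$ and are supported where $\rho\le3\ell$. Hence
$$|\mathcal R'|\lesssim\ell^{3.4}\rho^{-4}\le\ell^{2.4}\rho^{-3}.\tag{22}$$
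From (18) and the bound on $c$ we also have
$$\rho|a|+\rho^2|\nabla a|\lesssim\ell^{1.4},\qquad|N(a)|\lesssim\ell^{2.8}\rho^{-3}.\tag{23}$$

### 5.4. The fixed point

Define
$$\psi'=\mathcal G_{1.04K}(\chi_0h),\qquad f'=-\chi\big(\beta_{\delta^2}\mathcal R+\mathcal R'+N(a)\big).$$

*The map preserves $\mathcal C$.* The form $f'$ is even, and $|f'|\lesssim\ell^{2.1}\rho^{-3}$ by (20), (22) and (23).

By Lemma 6, $|\psi'|\lesssim\ell^{1.04}$. Interpolation in (18) shows that the local parabolic $C^\alpha$-norm of $\chi_0h$ is $\lesssim\ell^{1.04}$. Schauder estimates on cylinders of radius $e^{-s}$ then show that the local $C^{2+\alpha}$-norm of $\psi'$ is $\lesssim\ell^{1.04}$. For pairs of points farther apart than this radius, the Hölder bound follows from the supremum bounds. So $(\psi',f')\in\mathcal C$.

*The image is precompact.* Only finitely many $Q_j$ meet any set $\{t\le-\varepsilon\}$. By interior $L^p$ estimates, $b_j$ and $gcg^{-1}$ are locally bounded in parabolic $C^{1+\alpha}$, uniformly over $\mathcal C$. The form $f'$ is a smooth expression in the coordinates and in
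$$\phi,\ \phi_y,\ \phi_{yy},\ \phi_t,\ q_j,\ \eta_j,\ b_j,\ \partial b_j,\ c,\ \partial c,$$
where $c$ enters only on $\{|z|\ge\ell\}$. So $f'$ is locally bounded in $C^\alpha$. The Arzelà–Ascoli theorem applies to both $f'$ and $\psi'$.

*The map is continuous.* The data $q_j$, $f_j$ and $\eta_j$ depend continuously on $(\psi,f)$. So do $b_j$ and $\partial b_j$, by the compactness just noted and uniqueness of forward solutions. Continuity of $c$, $\partial c$, $\psi'$ and $f'$ then follows from Lemma 6 and the same compactness.

By the Schauder–Tychonoff theorem there is a fixed point $(\psi,f)$.

*The fixed point is smooth.* Since $\psi_t-\psi_{yy}=\chi_0h$ and $h$ is smooth, $\psi$ is smooth. If $f$ is locally in parabolic $C^{k+\alpha}$, then $b_j$ and $gcg^{-1}$ are locally in $C^{k+2+\alpha}$. Hence $f=f'$ is locally in $C^{k+1+\alpha}$. By induction, $f$ and $a$ are smooth.

*The fixed point solves the equation.* Let $\mathbb A=\mathbb A_\phi+a+\sum_k\nabla_ka_k\,dt$. Where $\chi=1$, the first term on the right of (19) vanishes. There also $(1-\beta_\ell)P^\flat c=-(1-\beta_{\delta^2})\mathcal R$, because $2\ell\le\delta^2$. So (14) and (19) give
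$$Y(\mathbb A)=f+\mathcal R-(1-\beta_{\delta^2})\mathcal R+\mathcal R'+N(a)=f-f'=0.$$
After a gauge transformation, we have a smooth Yang–Mills flow on $\{|y|<1,\ |z|<1\}\times[-t_0/2,0)$.

### 5.5. The singularity

Up to gauge, the spatial curvature is
$$F=F_{A_{\phi(y,t)}}+dy\wedge Z_\phi\phi_y+Da+a\wedge a.$$
The second term has squared $L^2$-norm $\lesssim\ell^2$. By (23), the last two have squared $L^2$-norm $\lesssim\ell^{2.8}\int_{|z|<1}\rho^{-4}dz\lesssim\ell^{2.8}$.

On each slice, the first term is the curvature of the standard instanton at scale $|\phi(y,t)|$. This scale tends to zero uniformly in $y$ as $t\uparrow0$. Hence the energy is bounded, and
$$|F(t)|^2dV\to\mathcal E_1\,\mathcal H^1\llcorner\{z=0\}.$$

All the terms tend to zero locally uniformly off the axis, so $\Sigma\subset\{z=0\}$. By $\epsilon$-regularity, the curvature stays bounded near every point outside $\Sigma$. Since the limit measure is singular along the whole axis, $\Sigma=\{z=0\}$.

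Finally, (4) shows that the total dissipation on the ball of radius $1/2$ is finite. Restrict to that ball, rescale, and translate time. This proves Theorem 2. ∎
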